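\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\1}{\mathds 1}
\newcommand{\gH}{\mathfrak H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\bx}{\mathbf x}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Dynamical stability for 2D attractive Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a many-body version of Dodson's space-time bound for the mass-critical non-linear Schr\"odinger (NLS) equation. For $N$ bosons in the plane, at any coupling below the collapse threshold, the interaction energy per particle has a time integral bounded independently of $N$. This holds for all diluteness exponents, over polynomially long times, and for every initial state below the energy needed to resolve the interaction potential. No condensation is assumed. The bound contains stability of the second kind, and yields the NLS limit of the dynamics at the critical regularity $L^2$.
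\end{abstract}

\maketitle

\section{Introduction}

Our subject is a gas of $N$ bosons in the plane, governed by the Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\Delta_j+\frac1{N-1}\sum_{i<j}N^{2\beta}w\big(N^\beta(x_i-x_j)\big)
\end{equation}
on $\gH_N=L^2_{\rm sym}(\R^{2N})$. Neither the exponent $\beta>0$ nor the potential $w$ depends on $N$, and we mainly have in mind that $w$ has a negative part. For large $N$ the gas should follow the NLS equation
\begin{equation}\label{eq:nls}
i\partial_tu=-\Delta u+b|u|^2u,\qquad b=\int_{\R^2}w,\qquad \|u\|_{L^2}\le1 .
\end{equation}
Let $a^*$ be the best constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2\ge\frac{a^*}2\|u\|_{L^4}^4 .
\end{equation}

When $b>-a^*$, two different statements express that \eqref{eq:nls} does not collapse. The first is static: by \eqref{eq:GN}, the energy is non-negative. The second is dynamical and lies much deeper. Dodson \cite{D1,D2} proved that all solutions are global and satisfy
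\begin{equation}\label{eq:dodson}
\int_\R\int_{\R^2}|u(t,x)|^4\,dx\,dt\le C
\end{equation}
with a constant depending only on $b$. The energy, which may be infinite, plays no role. The bound is invariant under translations, Galilean boosts and dilations. It says that a solution cannot stay concentrated, or concentrate over and over again, at any place, velocity or scale.

The many-body form of the static statement is stability of the second kind, $H_N\ge-CN$. It was proved, in the presence of a trap, for restricted values of $\beta$ in \cite{LNR2,LNR3} and for $\beta<1$ by Nam and Rougerie \cite{NR}. Junge and Visconti \cite{JV} then reached all $\beta$, and even interactions of range $e^{-N^\alpha}$ with $\alpha<1$. Their result enters the recent work of Frank and Seiringer \cite{FS} on point interactions. The derivations of the focusing equation \eqref{eq:nls} in \cite{CH1,JP,NN,BDN,Re} concern well-prepared states, which are condensed on a regular profile and have bounded energy per particle.

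In this paper we prove the many-body form of the dynamical statement \eqref{eq:dodson}. The main difficulty is that a general $N$-body state is not described by \eqref{eq:nls}. It may contain many clusters of all sizes, from entangled pairs to macroscopic condensates, living on an unbounded number of length scales. The problem being critical, all these scales carry the same weight.

\section{Main result}

Throughout, $w$ is real, even, bounded and compactly supported. We assume that it is Hartree-stable in the sense of \cite{LNR2}: for some $0<\eps_1<1$,
\begin{equation}\label{eq:stab}
(1-\eps_1)\int|\nabla u|^2+\frac12\iint|u(x)|^2w(x-y)|u(y)|^2\,dx\,dy\ge0
\end{equation}
for all $u\in H^1(\R^2)$ with $\|u\|_{L^2}=1$. This follows from $\int|w_-|<a^*$, and implies $b>-a^*$ by dilating $u$. For $w\le0$ it is thus equivalent to $b>-a^*$. We set
$$W(x)=\jb{x}^{-4},\qquad \jb x=(1+|x|^2)^{1/2},$$
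so that $|w|\le CW$.

\begin{theorem}[\textbf{Dynamical stability of 2D Bose gases}]\label{thm:main}\mbox{}\\
Assume \eqref{eq:stab} and fix any $\beta,\kappa>0$. There are $C,\eps_0>0$ such that, for all $N\ge2$ and all $\Psi\in\gH_N$ in the spectral subspace $\{H_N\le\eps_0N^{1+2\beta}\}$, the evolution $\Psi_t=e^{-itH_N}\Psi$ satisfies
\begin{equation}\label{eq:main}
\int_{|t|\le N^\kappa}\Big\langle\Psi_t,\;N^{2\beta}W\big(N^\beta(x_1-x_2)\big)\Psi_t\Big\rangle\,dt\le C\|\Psi\|^2 .
\end{equation}
\end{theorem}

\begin{proof}[Remarks]\mbox{}\\
\noindent\textbf{1.} If $\Psi_t$ is replaced by $u(t)^{\otimes N}$, the integrand tends to a multiple of $\int|u(t)|^4$, so \eqref{eq:main} is the counterpart of \eqref{eq:dodson}. For the states we allow, the integrand can be as large as $cN^{2\beta}$ at a given time. Conservation of energy therefore gives no useful information.

\medskip
\noindent\textbf{2.} For a normalized $\Psi$ in a subspace $\{H_N\le E\}$ with $E<0$, the integrand is at least $c|E|/N$ at all times. Hence \eqref{eq:main} gives $H_N\ge-CN^{1-\kappa}$, which recovers stability of the second kind for all $\beta$. It also follows that \eqref{eq:stab} is sharp up to the endpoint. If it fails with $\eps_1=0$, then $H_N$ has spectrum below $-cN^{1+2\beta}$ and \eqref{eq:main} is false. \emph{Static and dynamical stability thus have the same threshold.}

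\medskip
\noindent\textbf{3.} Some restriction on time is necessary. When $b<0$ two particles bind \cite{Si}, so by the previous remark the integral over $\R$ can diverge. We expect \eqref{eq:main} to persist for exponentially long times, but do not prove this. The energy cut-off excludes macroscopic concentration at the scale $N^{-\beta}$, where \eqref{eq:nls} is not the right equation. We do not treat external potentials, and $C,\eps_0$ are not explicit.

\medskip
\noindent\textbf{4.} In spectral terms, \eqref{eq:main} is a Kato smoothing estimate \cite{Ka}, uniform in $N$. The $N$-body smoothing and Strichartz estimates we know for long times are either perturbative, in dimension at least three and with an $N$-dependent smallness condition \cite{IO,Ho}, or use repulsion \cite{La}. The space-time bounds of Klainerman--Machedon type \cite{KM,CP,CH2}, and the global result \cite{CH3}, require bounds on all moments of the energy per particle. To our knowledge \eqref{eq:main} is new even for small or non-negative $w$.

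\medskip
\noindent\textbf{5.} The proof has two parts. The first is a positive commutator estimate in the spirit of interaction Morawetz inequalities \cite{CKSTT,PV}, but with a bounded observable acting on all scales. It shows that pairs can only keep colliding inside larger clusters. Its critical term is handled by a direct use of the monogamy of bosonic correlations, the principle behind the de Finetti theorem \cite{BH} used in \cite{NR,JV}. The second part rules out long-lived clusters by means of \eqref{eq:dodson}. There we adapt Burq's defect measure proof of non-trapping estimates \cite{Bu} to the infinite-dimensional Wigner measures of Ammari and Nier \cite{AN1,AN2}. The use of the superposition principle for such measures comes from \cite{AL}.
\end{proof}

The estimate can replace the usual energy bounds in the large $N$ limit. Let $\B$ be the closed unit ball of $L^2(\R^2)$ with its weak topology, $S_t$ the flow of \eqref{eq:nls} on $\B$, and $\gamma^{(k)}_N(t)$ the $k$-body density matrix, of trace one, of $e^{-itH_N}\Psi_N$.

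\begin{corollary}[\textbf{NLS limit at critical regularity}]\label{cor:dyn}\mbox{}\\
Assume \eqref{eq:stab} and let $\Psi_N\in\gH_N$ be normalized, with $\langle\Psi_N,H_N\Psi_N\rangle\le o(N^{1+2\beta})$. Let $\mu_0$ be a probability measure on $\B$. If
$$\gamma^{(k)}_N(t)\rightharpoonup_*\int\big|(S_tu)^{\otimes k}\big\rangle\big\langle(S_tu)^{\otimes k}\big|\,d\mu_0(u)\qquad\text{for all }k$$
holds at $t=0$, then it holds for all $t\in\R$. If $\gamma_N^{(1)}(0)\to|u_0\rangle\langle u_0|$ in trace norm, then for every $\kappa>0$
\begin{equation}\label{eq:unif}
\lim_{N\to\infty}\ \sup_{|t|\le N^\kappa}\Tr\Big|\gamma_N^{(1)}(t)-|S_tu_0\rangle\langle S_tu_0|\Big|=0 .
\end{equation}
\end{corollary}

\begin{proof}[Remarks]\mbox{}\\
\noindent\textbf{1.} A measure $\mu_0$ always exists along a subsequence. Every normalized $u_0\in L^2(\R^2)$ can occur in \eqref{eq:unif}, and the energy per particle may diverge.

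\medskip
\noindent\textbf{2.} The closest result is that of Reichmann \cite{Re}, which covers all $\beta$ and some exponential scalings. It gives the finer norm approximation, at fixed times, for $H^4$ condensates whose excitations have bounded total energy.
\end{proof}

\section{Proof}

Until Section~\ref{sec:cor} we take the range of the potential as unit of length. Then $H_N$ becomes $N^{2\beta}H$ and the time interval becomes $[-T,T]$, where
$$H=H_0+\frac1{N-1}\sum_{i<j}w_{ij},\qquad H_0=\sum_j-\Delta_j,\qquad T=N^{2\beta+\kappa}.$$
We write $x_{ij}=x_i-x_j$ and $w_{ij}=w(x_{ij})$. The momentum conjugate to $x_{ij}$ is $p_{ij}=(p_i-p_j)/2$. The letters $K$ and $M,\Lambda\ge1$ denote powers of two. For an operator $X$, we denote by $X_K$ its image under the unitary substitution $x\to Kx$, $p\to p/K$. The exponent $n$ is arbitrarily large and may change from line to line. Constants implied by $\lesssim$ never depend on $N$.

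\subsection{Known tools}

We use the following four results. For a $k$-body operator $F$ we write $F(u)=\langle u^{\otimes k},Fu^{\otimes k}\rangle$.

\medskip
\noindent\emph{Hartree's theory} \cite[Theorem 1.1]{LNR1}. For a fixed bounded potential of compact support, the ground state energy per particle converges to the Hartree minimum. We apply this to $w/(1-\eps_1)$. Since the bosonic ground state energy is the absolute one,
\begin{equation}\label{eq:hartree}
H\ge\eps_1H_0-o(N)\qquad\text{on }L^2(\R^{2N}).
\end{equation}

\noindent\emph{The weak de Finetti theorem} \cite{AN1,LNR1}. Let $G_N\ge0$ be operators on $\gH_N$ with bounded traces. Along a subsequence, there is a finite phase-invariant measure $\nu$ on $\B$ such that $\Tr(G_NF)\to\int F(u)\,d\nu$ for all compact $k$-body operators $F$, $k\ge1$. These limits determine $\nu$ on $\B\setminus\{0\}$.

\medskip
\noindent\emph{Dodson's theorem} \cite{D1,D2}. For $b>-a^*$ and $u\in\B$, the solution $S_tu$ is global, conserves the $L^2$ norm and satisfies \eqref{eq:dodson}. Moreover $e^{-it\Delta}S_tu$ has limits $u_\pm$ in $L^2$ as $t\to\pm\infty$.

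We add two standard facts. By Strichartz estimates, distributional solutions in $L^\infty_tL^2_x\cap L^4_{t,x}$ are unique. Also,
\begin{equation}\label{eq:weakcont}
u_m\rightharpoonup0\ \text{ and }\ t_m\text{ bounded}\quad\Longrightarrow\quad S_{t_m}u_m\rightharpoonup0 .
\end{equation}
Indeed, by \eqref{eq:dodson} and local smoothing these solutions are precompact in $L^3_{\rm loc}(\R^3)$ and weakly equicontinuous in time. Any limit is a solution with zero datum.

\medskip
\noindent\emph{The superposition principle} \cite[Theorem 7.1]{AT}. Let $(\nu_s)_{0\le s\le1}$ be a weakly continuous curve of probability measures on $\R^{\mathbb N}$, and let $c_j$ be Borel functions in $L^1(d\nu_s\,ds)$. Assume that $\frac d{ds}\int\phi\,d\nu_s=\int\sum_jc_j\partial_j\phi\,d\nu_s$ for all smooth cylindrical $\phi$. Then the $\nu_s$ are the time marginals of a probability measure on curves with absolutely continuous components solving $\dot q_j=c_j(q)$.

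\subsection{Reduction to quasimodes}

Fix a smooth radial $0\le\chi\le1$, equal to $1$ on $\{|p|\le1\}$ and to $0$ on $\{|p|\ge2\}$, and let $\psi=\chi-\chi(2\,\cdot)$. In the relative variable of a pair, set $P_{\le K}=\chi(p/K)=1-P_{>K}$ and $P_K=\psi(p/K)$. Superscripts indicate the pair. Along with $W$ we control the local smoothing form
$$\cW=\sum_KK^2P_K\,\vartheta(Kx)\,P_K,\qquad\vartheta(x)=\jb x^{-1}\log^{-8}(e+|x|).$$

We need three elementary facts. First, for $m\in C_c^\infty(\R^d)$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:bern}
|m(p/K)\Phi|^2\lesssim K^d\jb{K\,\cdot}^{-n}*|\Phi|^2 .
\end{equation}
So such multipliers are bounded for weights that are powers of $\jb{Kx}$, and $m(p/K)$ can be omitted in \eqref{eq:bern} if $\Phi$ has frequencies $O(K)$. Second, the Hardy--Littlewood maximal function of $\vartheta$ is $O(\vartheta)$. Third, for $\ell\ge1$ and $K'\ge K/16$,
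\begin{equation}\label{eq:weights}
\frac{K^2}\ell\jb{Kx/\ell}^{-2}\lesssim\log^8(2\ell)\,\Big(\frac K{K'}\Big)^{1/2}K'^2\,\vartheta(K'x).
\end{equation}

\begin{proposition}[\textbf{Quasimodes}]\label{pro:quasi}\mbox{}\\
There are $C,\eps_0>0$ such that, if $\Psi\in\gH_N$, $E\le\eps_0N$ and $\|(H-E)\Psi\|\le\|\Psi\|/T$, then
$$\langle\Psi,(W_{12}+\cW_{12})\Psi\rangle\le C\|\Psi\|^2/T .$$
\end{proposition}

We argue by contradiction. Since $w$ is bounded, these states satisfy $\|\nabla_1\Psi\|\lesssim\|\Psi\|$. As $\cW\lesssim p^2$, the claim is trivial for bounded $N$. If it fails, there is thus a sequence of quasimodes with $N\to\infty$ and $E\le o(N)$ which we can normalize so that, with $\omega(X)=\langle\Psi,X\Psi\rangle$,
\begin{equation}\label{eq:norm}
\omega(W_{12}+\cW_{12})=1,\qquad\|\Psi\|^2+\|\nabla_1\Psi\|^2=o(T).
\end{equation}
We keep this sequence until the proposition is proved. It is almost stationary:
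\begin{equation}\label{eq:stat}
|\omega([H,X])|\le o(1)\|X\|\qquad\text{for all bounded }X.
\end{equation}
It also has no triple collisions at the scale of the potential:
\begin{equation}\label{eq:notriple}
\omega(W_{12}W_{13})\to0 .
\end{equation}
To see this, let $\Phi=W_{12}^{1/2}\Psi$. As $|\nabla W^{1/2}|\lesssim W^{1/2}$, the IMS formula gives $\langle\Phi,H\Phi\rangle\le o(N)$. By \eqref{eq:hartree} and symmetry, $\|\nabla_3\Phi\|\to0$. Now apply \eqref{eq:GN} in the variable $x_3$.

\subsection{From pairs to clusters}

Let $\bx^{(k)}=(x_{12},\dots,x_{1k})$. The goal of this subsection is

\begin{proposition}[\textbf{Clusters}]\label{pro:cluster}\mbox{}\\
We have $\displaystyle\liminf_{N\to\infty}\sum_{K\le1}K^2\big\|\jb{K\bx^{(4)}}^{-4}\Psi\big\|^2>0$.
\end{proposition}

We first build an observable that increases along the free evolution of a pair. We shall use that, for any circle $\mathcal C$, any $y_0\in\R^2$ and any $\ell\ge1$,
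\begin{equation}\label{eq:circle}
\int\jb{\dist(y,\mathcal C)}^{-n}\jb{(y-y_0)/\ell}^{-n}\,dy\lesssim\ell .
\end{equation}

\begin{lemma}[\textbf{Positive commutator}]\label{lem:A}\mbox{}\\
There is a self-adjoint, parity-invariant operator in the variable $x_{12}$,
$$A=\sum_{K\le1}B_K+C_0\sum_{M\le T}\log^{-8}(2M)\sum_KA^M_K,$$
such that $\|A\|\lesssim1$ and $\liminf\omega(i[H_0,A])>0$. Here $B$ has a Schwartz kernel, and $A^M$ acts on the frequencies $1/2\le|p|\le2$. With $r=\jb{y+z}$ and $\rho=\max(1,r/M)$, its kernel satisfies
\begin{equation}\label{eq:kernel}
|A^M(z+y,z-y)|\lesssim\rho^{-1}\jb{y\cdot z/r}^{-n}\jb{y/\rho}^{-n}\jb{r/T}^{-n}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: the operators $A^M$.} Pick a radial Schwartz function $\zeta\ge0$, with $\zeta\ge1$ on the unit disk and $\hat\zeta$ supported in the disk of radius $1/2$. The relative kinetic energy is $2p^2$. We set
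$$D^M=M^{-1}P_1\zeta(x/M)P_1,\qquad A^M=\int_{-\infty}^0e^{t/T}e^{2itp^2}D^Me^{-2itp^2}dt,$$
so that $i[2p^2,A^M]=D^M-A^M/T$.

The Weyl symbol of $D^M$ is $M^{-1}d(x/M,\xi)$, where $d$ stays in a bounded set of Schwartz functions supported in $1/4\le|\xi|\le3$. The free evolution transports Weyl symbols exactly. So the symbol of $A^M$ is $\alpha(x/M,\xi)$ where, with $\nu=M/T\le1$,
$$\alpha(Y,\xi)=\int_{-\infty}^{s_1}e^{-\nu(s_1-s)}d(4s\xi+s_2\xi^\perp,\xi)\,ds,\qquad Y=4s_1\xi+s_2\xi^\perp .$$
Call the integral $G(s_1,s_2,\xi)$. Since $\partial_{s_1}G=-\nu G+d$, any derivative of $G$ of order $j$ in $s_1$ is $O(\jb{s_1}^{-j}\jb{s_2}^{-n}\jb{\nu s_1}^{-n})$. For $|Y|\le1$, $\alpha(Y,\cdot)$ is bounded in $C_c^\infty$. For $|Y|\ge1$, take the first axis along $Y$. Then $s_1=|Y|\xi_1/(4|\xi|^2)$, $s_2=-|Y|\xi_2/|\xi|^2$ and $|s_1|+|s_2|\approx|Y|$. The chain rule gives
$$|\partial_{\xi_1}^j\partial_{\xi_2}^l\alpha|\lesssim|Y|^l\jb{|Y|\xi_2}^{-n}\jb{\nu Y}^{-n}.$$
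Integrating by parts in $A^M(z+y,z-y)=(2\pi)^{-2}\int e^{2iy\cdot\xi}\alpha(z/M,\xi)\,d\xi$, we bound this kernel by
$$C\jb{z/M}^{-1}\lambda^{-n}\jb{z/T}^{-n},\qquad\lambda=\big\langle y\cdot z/\jb z\big\rangle\,\big\langle y/\jb{z/M}\big\rangle .$$
Now $|y+z|\le|z|+|y|$ and $|z|\le|y+z|+|y\cdot z|/|z|$. So $r/\jb z$ and its inverse are $O(\lambda)$, and \eqref{eq:kernel} follows.

With $x=z+y$ and $x'=z-y$ we have $4y\cdot z=|x|^2-|x'|^2$, hence $\jb{|x|-|x'|}\lesssim\jb{y\cdot z/r}$. By \eqref{eq:circle},
\begin{equation}\label{eq:schur}
\sup_x\int\jb{|x|-|x'|}^{n}|A^M(x,x')|\,dx'\lesssim1 .
\end{equation}
Thus $A^M$ is uniformly bounded, and so is $\sum_KA^M_K$ by the frequency supports. Finally $\vartheta\lesssim\sum_M\log^{-8}(2M)M^{-1}\zeta(\cdot/M)$, where the terms $M>T$ add up to $O(1/T)$. Therefore
\begin{equation}\label{eq:comm}
i\Big[2p^2,\sum_{M\le T}\log^{-8}(2M)\sum_KA^M_K\Big]\ge c\,\cW-Cp^2/T .
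\end{equation}

\emph{Step 2: the operator $B$.} View $\Psi$ as a Hilbert-space valued function of $x=x_{12}$ and let $e_K=K\|\vartheta(Kx)^{1/2}P_K\Psi\|$, so that $\sum e_K^2=\omega(\cW_{12})$. By \eqref{eq:bern}, both $P_K\Psi(x)$ and $K^{-1}\nabla P_K\Psi(x)$ are $O(\jb{Kx}^{3/4}e_K)$. Hence
$$\|P_K\Psi(x)-P_K\Psi(0)\|\lesssim|Kx|^{3/4}e_K .$$
We use this for $K\le1$. For $K>1$, \eqref{eq:weights} gives $\|W^{1/2}P_K\Psi\|\lesssim K^{-1/4}e_K$. Summing,
$$\omega(W_{12})\lesssim\|P_{\le1}\Psi(0)\|^2+\omega(\cW_{12}).$$
Expand $\|P_{\le1}\Psi(0)\|^2$ as a sum over two frequencies $K,K'\le1$. The terms with $1/4\le K/K'\le4$ are $O(\omega(\cW_{12}))$ in total. The others add up to $\sum_{K\le1}K^2\omega(i[2p^2,B_K])$, where $B$ has the momentum space kernel
$$\frac{\psi(p)\chi(8p')+\chi(8p)\psi(p')}{8i\pi^2(|p|^2-|p'|^2)}\in C_c^\infty(\R^4).$$
In position space, $\sum B_K$ has a kernel of size $O((|x|+|x'|)^{-2})$, so it is bounded. For $C_0$ large the lemma follows from \eqref{eq:comm} and \eqref{eq:norm}.
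\end{proof}

Next we estimate the effect of a third particle. We use the coordinates
$$y=x_3-x_1,\qquad z=x_3-x_2,\qquad\bx=(y,z),$$
together with $x_3$ and $z_j=x_3-x_j$ for $j\ge4$. Define
$$\cN(\Phi)=\langle\Phi,(\cW_{13}+\cW_{23})\Phi\rangle,\qquad\cT(\Phi)=\sum_{i=1,2}\sum_KK^2\big\|\jb{K\bx}^{-3/4}P^{i3}_K\Phi\big\|^2\lesssim\cN(\Phi).$$

\begin{lemma}[\textbf{Hardy inequality}]\label{lem:hardy}\mbox{}\\
We have $\displaystyle\int|\bx|^{-2}|\Phi|^2\lesssim\int|\bx|^{-7/4}|y+z|^{-1/4}|\Phi|^2\lesssim\cT(\Phi)$.
\end{lemma}

\begin{proof}
Write $\Phi=\sum_K\Phi_K$ with $\Phi_K=P^{13}_KP^{23}_{\le K}\Phi+P^{13}_{\le K/2}P^{23}_K\Phi$. The numbers $a_K=K\|\jb{K\bx}^{-3/4}\Phi_K\|$ satisfy $\sum a_K^2\lesssim\cT(\Phi)$. At fixed center of mass, $\Phi_K$ has frequencies $O(K)$ in $\bx\in\R^4$. For dyadic $\ell>0$ and $\sigma\le1$, let $S=\{|\bx|\le\ell,\ |y+z|\le\sigma\ell\}$. Then
$$\1_S*K^4\jb{K\,\cdot}^{-n}\lesssim\min(1,K\ell)^2\min(1,\sigma K\ell)^2\jb{K\ell}^{3/2}\jb{K\bx}^{-3/2},$$
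so by \eqref{eq:bern} $\ell^{-1}\|\1_S\Phi_K\|\lesssim\min(1,\sigma K\ell)\jb{K\ell}^{-1/4}a_K$. Young's inequality yields $\sum_\ell\ell^{-2}\|\1_S\Phi\|^2\lesssim\sigma^{1/2}\cT(\Phi)$. Multiply by $\sigma^{-1/4}$ and sum over $\sigma$.
\end{proof}

Let $R$ denote restriction to $\{x_1=x_3\}$. If $X$ acts on $x_{12}$, then, at fixed $x_3$ and $z_j$,
$$(RX\Phi)(x)=4\int X(z+y,z-y)\,\Phi(y,z)\big|_{z=x-y}\,dy .$$
For dyadic $r\ge1$ we set
$$R^{M,r}\Phi=\sum_K\1(r\le K|x|<2r)\,RA^M_K\Phi .$$
The terms of this sum have disjoint supports. The next lemma is the core of the argument. Its second bound is not summable over $r$, and the third supplies the missing decay.

\begin{lemma}[\textbf{Three-body terms}]\label{lem:three}\mbox{}\\
Let $\Phi$ be symmetric in all variables other than $x_3$. Then
\begin{align}
\|R^{M,r}\Phi\|&\lesssim r\,\cT(\Phi)^{1/2},\label{eq:t1}\\
\|R^{M,r}\Phi\|&\lesssim\log^5(2r)\jb{r/T}^{-1}\,\cN(\Phi)^{1/2},\label{eq:t2}\\
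\|R^{M,r}\Phi\|&\lesssim\log^5(2r)\jb{r/T}^{-1}M\big(r^{-1/6}+N^{-1/2}\big)\,\cN(\Phi)^{1/2}.\label{eq:t3}
\end{align}
\end{lemma}

\begin{proof}
The factor $\jb{r/T}^{-1}$ comes directly from \eqref{eq:kernel} and we omit it. Let $\rho=\max(1,r/M)$.

\emph{Step 1: bounds without symmetry.} By \eqref{eq:kernel}, \eqref{eq:schur} and Cauchy--Schwarz,
$$\|R^{M,r}\Phi\|^2\lesssim\sum_KK^2\int U(K\bx)|\Phi|^2,\qquad U=\frac{\1(r\le|y+z|<2r)}{\rho\,\jb{y\cdot z/r}^{n}\jb{y/\rho}^{n}} .$$
Since $U\lesssim\jb{\bx/r}^{-4}$, Lemma~\ref{lem:hardy} gives \eqref{eq:t1}.

Functions of $p_{13}$ act by convolution in $y$ at fixed $z'=z-y/2$. We have $2y\cdot z=|y+z'|^2-|z'|^2$, and $|y+z'|+|z'|\gtrsim r$ on the support of $U$. So $|y\cdot z|/r$ controls the distance from $y$ to a circle that depends only on $z'$. By \eqref{eq:circle}, for $\ell\ge1$ and $\ell^*=\max(\ell,\rho)$,
\begin{equation}\label{eq:conv}
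\ell^{-2}\jb{\cdot/\ell}^{-n}*_yU\lesssim\frac1{\ell\ell^*}\jb{y/\ell^*}^{-4}\jb{z'/r}^{-4}.
\end{equation}
In the $K$-th term, split $\Phi=P^{13}_{\le K/r}\Phi+\sum_{K'>K/r}P^{13}_{K'}\Phi$. For the first piece use \eqref{eq:bern} and \eqref{eq:conv} with $\ell=r$. The sum over $K$ is then $O(\int|\bx|^{-2}|\Phi|^2)$. For the other pieces,
$$K\|U(K\bx)^{1/2}P^{13}_{K'}\Phi\|\lesssim\log^4(2r)\min\big(1,(K/K')^{1/4}\big)\,K'\|\vartheta(K'y)^{1/2}P^{13}_{K'}\Phi\| .$$
For $K'\le K$ this follows from \eqref{eq:bern} and \eqref{eq:conv} with $\ell=K/K'$. For $K'>K$ it follows from $U\le\rho^{-1}\jb{y/\rho}^{-2}$ and \eqref{eq:weights}. Young's inequality in $K,K'$ costs one more factor $\log(2r)$, and \eqref{eq:t2} follows.

\emph{Step 2: monogamy.} Let $\delta(y,z)=\big||y+z|-|y-z|\big|$ and $S=\{|y+z|\le r,\ \delta\le1\}$. On $S$ we have $|y|\le2r$ and $|y\cdot z|\le r$. We claim that, if $f\ge0$ is symmetric in $z,z_4,\dots,z_N$, then
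\begin{equation}\label{eq:mono}
\Big\|\int(\1_Sf)(y,x-y)\,dy\Big\|^2\lesssim\Big(r^{2/3}+\frac rN\Big)\|\1(|y|\le2r)f\|^2 .
\end{equation}
At fixed $x$, the variable $y$ lies in an annulus of unit thickness and radius at most $r$. The part of it where $\min(|y|,|z|)\le r^{2/3}$ has area $O(r^{2/3})$, and is handled by Cauchy--Schwarz. On the rest $S_1$ of $S$, we use Cauchy--Schwarz with the weight
$$m(y)=1+\#\{j\ge4:(y,z_j)\in S_1\}.$$
The condition $(y,z_j)\in S_1$ confines $y$ to a strip of width $2r^{1/3}$, which meets the annulus in a set of area $O(r^{2/3})$. Hence
$$\int\1_{S_1}(y,x-y)\,m(y)\,dy\lesssim r+Nr^{2/3}.$$
On the other hand, when $(y,z)\in S_1$ the weight $m(y)$ counts all the points among $z,z_4,\dots,z_N$ that are related to $y$ by $S_1$. By symmetry,
$$\int\1_{S_1}(y,z)\frac{f^2}{m(y)}\le\frac1{N-2}\int_{|y|\le2r}f^2 .$$
This proves \eqref{eq:mono}.

Let $\mathsf K$ be the operator in \eqref{eq:mono} with $\1_S$ replaced by $r^{-1}\jb\delta^{-n}\jb{(y+z)/r}^{-n}$. This kernel is $O(r^{-1}\sum_\Lambda\Lambda^{-n}\1_{\Lambda S})$, so dilating \eqref{eq:mono} gives
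\begin{equation}\label{eq:mono2}
\|\mathsf Kf\|^2\lesssim\big(r^{-1/3}+N^{-1}\big)\,r^{-1}\|\jb{y/r}^{-1}f\|^2 .
\end{equation}
The same holds with the roles of $y$ and $z$ exchanged.

\emph{Step 3: proof of \eqref{eq:t3}.} The term $K=1$ of $R^{M,r}$ has a kernel dominated by that of $CM\mathsf K$. Since $p_{12}=p_{13}-p_{23}$, it annihilates $P^{13}_{\le1/16}P^{23}_{\le1/16}\Phi$. So we may replace $\Phi$ by
$$\Phi_1+P^{13}_{\le1/16}\Phi_2,\qquad\Phi_i=P^{i3}_{>1/16}\Phi .$$
The operator $P^{13}_{\le1/16}$ is an average of translations with a Schwartz weight. A translation by $s$ changes the kernel of $\mathsf K$ by a factor at most $C\jb s^{2n}$. The norm of the term is thus at most $CM(\|\mathsf K|\Phi_1|\|+\|\mathsf K|\Phi_2|\|)$. Now $|\Phi_1|$ is symmetric in $z,z_4,\dots,z_N$ and $|\Phi_2|$ is symmetric in $y,z_4,\dots,z_N$. By \eqref{eq:mono2} and scaling,
$$\|R^{M,r}\Phi\|^2\lesssim M^2\big(r^{-1/3}+N^{-1}\big)\sum_{i=1,2}\sum_K\frac{K^2}r\big\|\jb{Kx_{i3}/r}^{-1}P^{i3}_{>K/16}\Phi\big\|^2 .$$
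We conclude by \eqref{eq:weights} and Young's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:cluster}]
By Lemma~\ref{lem:A}, \eqref{eq:stat} and $\||w_{ij}|^{1/2}\Psi\|\lesssim1$, we have for large $N$
\begin{equation}\label{eq:start}
1\lesssim N^{-1}\||w_{12}|^{1/2}A\Psi\|+\||w_{13}|^{1/2}A\Psi\| .
\end{equation}

\emph{The first term tends to zero.} For $K>1$, \eqref{eq:schur} shows that $A^M_K$ is bounded on $L^2(\jb x^{-2}dx)$. By \eqref{eq:weights} its contribution to $\||w_{12}|^{1/2}A\Psi\|$ is $O(K^{-1/4})$. For $K\le1$ and $x$ in the support of $w$, the kernels of $A^M_K$ and $B_K$ are $O(K^2\jb{Kx'}^{-n})$. By \eqref{eq:bern} and \eqref{eq:weights}, their contribution is at most a constant times
$$K\|\jb{Kx_{12}}^{-2}\Psi\|\lesssim\sum_{K'}\min\big(1,(K/K')^{1/4}\big)e_{K'}\lesssim\log N,$$
since $e_{K'}\lesssim\min(1,K'\sqrt T)$. The left side is also $O(K\sqrt T)$. Altogether $\||w_{12}|^{1/2}A\Psi\|\lesssim\log^2N$.

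\emph{The second term.} Apart from the $R^{M,r}$, the operator $RA$ contains the $RB_K$ and the regions $K|x|<1$. These have a total kernel of size $O(|\bx|^{-2})$. At fixed $x=y+z$ we have $\int|\bx|^{-9/4}dy\lesssim|x|^{-1/4}$. By Cauchy--Schwarz and Lemma~\ref{lem:hardy}, their contribution is thus $O(\cT^{1/2})$. Next,
\begin{gather*}
\sum_{M,r}\frac{\log^5(2r)}{\log^8(2M)}\min\big(1,Mr^{-1/6}\big)\lesssim\sum_M\frac1{\log^2(2M)}<\infty,\\
\sum_{M,r}\frac{\log^5(2r)}{\log^8(2M)}\jb{r/T}^{-1}\min\big(1,MN^{-1/2}\big)\lesssim\frac1{\log N}.
\end{gather*}
We use \eqref{eq:t1} for finitely many $(M,r)$, and the better of \eqref{eq:t2} and \eqref{eq:t3} for the others. For any $\eps>0$ and all large $N$ this gives
$$\|RA\Phi\|^2\le\eps\,\cN(\Phi)+C_\eps\cT(\Phi).$$

Let $\Psi^s$ be $\Psi$ with $x_3$ replaced by $x_3+s$. Then
$$\||w_{13}|^{1/2}A\Psi\|^2=\int|w(s)|\,\|RA\Psi^s\|^2ds .$$
Undoing the shift replaces $\bx$ by $\bx^s=(y-s,z-s)$ in the weights. By the maximal function property of $\vartheta$, we have $\int|w(s)|\cN(\Psi^s)\,ds\lesssim1$. In $\cT$ the two terms $i=1,2$ are equal, and we use
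$$\jb{K\bx^s}^{-3/2}\lesssim\Lambda^{-1/4}\vartheta(K(y-s))+\1(K|\bx^s|\le\Lambda).$$
For $K\ge\Lambda^5$, the integral of the indicator against $|w(s)|$ is at most $C(\Lambda/K)^2\1(|y|\le C)\lesssim\Lambda^{-1/2}\vartheta(Ky)$. For smaller $K$, the indicator forces $K|\bx|\lesssim\Lambda^5$.

Choose $\eps$ small, then $\Lambda$ large, and relabel the particles. From \eqref{eq:start} we obtain a fixed $L$ such that
$$1\lesssim\sum_{K\le L}\langle\Phi_K,n_K\Phi_K\rangle,$$
where
$$\Phi_K=K\1(K|x_{12}|\le L)P^{12}_K\Psi,\qquad n_K=\frac1{N-2}\sum_{j\ge3}\1(K|x_{1j}|\le L).$$
Since $\sum\|\Phi_K\|^2\lesssim1$, Cauchy--Schwarz, symmetry and \eqref{eq:bern} give
$$1\lesssim\sum_{K\le L}\langle\Phi_K,n_K^2\Phi_K\rangle\lesssim\frac1N+\sum_{K\le L}K^2\big\|\jb{K\bx^{(4)}}^{-4}\Psi\big\|^2 .$$
The terms with $K>1$ tend to zero by \eqref{eq:notriple}.
\end{proof}

\subsection{The limit measure}\label{sec:measure}

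We now look at the clusters from all places, velocities and scales at once. Lemma~\ref{lem:hardy} shows that, for $k\ge3$,
\begin{equation}\label{eq:sum}
\sum_{K\le1}K^2\big\|\jb{K\bx^{(k)}}^{-2}\Psi\big\|^2\lesssim1,
\end{equation}
and each single term tends to zero by \eqref{eq:notriple}. For $2\le j\le k$, let $\Xi^{j}=\chi(x_{1j}/\Lambda)P^{1j}_{\le\Lambda}$. Using \eqref{eq:sum} for the spatial cut-off and \eqref{eq:weights} for the frequency cut-off, we get the tightness estimate
\begin{equation}\label{eq:tight}
\sum_{K\le1}K^2\big\|\jb{K\bx^{(k)}}^{-4}(1-\Xi^{j}_K)\Psi\big\|^2\lesssim\Lambda^{-1/2}.
\end{equation}
From now on all sums over $K$ are restricted to $K\le1$.

\begin{lemma}[\textbf{Sums over scales}]\label{lem:scales}\mbox{}\\
Let $k\ge3$. Let $X$ be an operator in the variables $\bx=\bx^{(k)}$, possibly depending on $K$, with
$$|X(\bx,\bx')|\lesssim h(x_{12})h'(x_{12}')\jb{\bx}^{-n}\jb{\bx'}^{-n},\qquad\|h\|_2\|h'\|_2\le\eta,\qquad\|h\|_\infty\|h'\|_2\lesssim\log\frac2K .$$
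Then $\|\sum X_K\|+\sum K^2|\omega(X_K)|\lesssim\eta$, and $\||w_{ij}|^{1/2}\sum X_K\Psi\|\lesssim\log^2N$ for $i<j\le k$. If $k\ge4$ and $i\le k$, then for any functions $\Phi_K$
\begin{equation}\label{eq:ext}
\Big\||w_{i,k+1}|^{1/2}\sum X_K\Phi_K\Big\|^2\lesssim\eta^2\sum K^2\big\|\jb{K\bx^{(k+1)}}^{-4}\Phi_K\big\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $\|h'\|_2=1$. Freeze the center of mass $x_c$ of the first $k$ particles, and all other particles. By Cauchy--Schwarz,
$$|X_K\Phi_K|\lesssim G_K(\bx)\,\|\jb{K\bx}^{-4}\Phi_K\|_{L^2(d\bx)},\qquad G_K=K^{k-1}h(Kx_{12})\jb{K\bx}^{-n}.$$
With \eqref{eq:sum} this bounds $\sum K^2|\omega(X_K)|$. It also gives $\||w_{ij}|^{1/2}X_K\Psi\|\lesssim\log(2/K)\min(1,K\sqrt T)$, whose sum is $O(\log^2N)$.

Take as coordinates $x_{12}$, $x_i-x_c$ and $k-3$ further relative variables, and bound $\jb{K\bx}^{-n}$ by a product. For $K'\le K$ and $a=x_c-x_{k+1}$ we find
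\begin{gather*}
\int G_KG_{K'}\,d\bx\lesssim\eta^2\Big(\frac{K'}K\Big)^{k-2},\\
\int G_KG_{K'}|w_{i,k+1}|\,d\bx\lesssim\eta^2\Big(\frac{K'}K\Big)^{k-3}\frac{KK'}{\jb{Ka}^4\jb{K'a}^4}.
\end{gather*}
By Schur's test, the second bound gives \eqref{eq:ext}. The first shows that the $G_K$ satisfy Bessel's inequality up to a constant. So do their analogues for $h'$, and this bounds $\|\sum X_K\|$.
\end{proof}

Call a $k$-body operator $F$ a \emph{test operator} if its kernel is a Schwartz function. With $g=e^{i\xi\cdot x}e^{-ia\cdot p}$, set
$$[F]=\int_{\R^4}g^{\otimes k}F(g^*)^{\otimes k}\,da\,d\xi,\qquad\Gamma_N(F)=\sum K^2\omega([F]_K).$$
The operators $g^{\otimes k}$ act only on the center of mass, and $[F]$ is a constant times the partial trace of $F$ over that variable. So $[F]$ has a Schwartz kernel in $\bx^{(k)}$, and all such kernels arise in this way. Moreover $[H_0,[F]_K]=K^2\big[[H_0,F]\big]_K$. For $k\ge3$, Lemma~\ref{lem:scales} bounds $\Gamma_N(F)$ by a Schwartz seminorm of $F$. We pass to a subsequence along which $\Gamma_N(F)\to\Gamma(F)$ for all such $F$.

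Let $\Pi=e^{\Delta-|x|^2}$ and $\theta(u)=\langle u,\Pi u\rangle$. The function $\theta$ is continuous on $\B$ and vanishes only at $0$.

\begin{lemma}[\textbf{de Finetti measure of the clusters}]\label{lem:mu}\mbox{}\\
There is a non-zero, phase-invariant, $\sigma$-finite measure $\mu$ on $\B\setminus\{0\}$ such that $\Gamma(F)=\int F(u)\,d\mu(u)$ for all test operators with $k\ge4$.
\end{lemma}

\begin{proof}
Let $F_0\ge0$ be a test operator on $k\ge3$ particles. Then $F\mapsto\Gamma_N(F_0\otimes F)$ is given by a non-negative operator on $\gH_{N-k}$ with bounded trace $\Gamma_N(F_0)$. Let $\nu_{F_0}$ be its weak de Finetti measure, restricted to $\B\setminus\{0\}$. Computing $\Gamma(F_0\otimes\Pi^{\otimes3}\otimes F)$ in two ways gives $\theta^3\nu_{F_0}=F_0(u)\,\nu_{\Pi^{\otimes3}}$. So $\mu=\theta^{-3}\nu_{\Pi^{\otimes3}}$ represents $\Gamma$ on all products $F_0\otimes F$. The general case follows by polarization and expansion in Hermite functions. The series converge absolutely, since $\Gamma$ grows at most polynomially on Hermite projectors.

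The operator $Y=\Xi^2\Xi^3\Xi^4$ has a Schwartz kernel in $\bx^{(4)}$, so $Y^*Y=[F]$ for a four-body test operator $F$. If $\mu=0$, then $\sum K^2\|Y_K\Psi\|^2\to0$. For large $\Lambda$, this and \eqref{eq:tight} contradict Proposition~\ref{pro:cluster}.
\end{proof}

The same polynomial growth shows that $\|u\|_-=\|(-\Delta+|x|^2)^{-n}u\|$ lies in $L^8(\mu)$ for $n$ large.

To identify the non-linearity we must exclude short-range pair correlations. We do so with the first-order version of the correlation structure of \cite{ESY}. Write $V^\sigma=\sigma^{-2}V(\cdot/\sigma)$.

\begin{lemma}[\textbf{Contact limit}]\label{lem:contact}\mbox{}\\
Let $V$ be even, bounded and compactly supported, and let $F$ be a test operator with $k\ge5$. Then
$$\sum\omega(V_{12}[F]_K)\to\Big(\int V\Big)\int\big\langle u^{\otimes k},\delta(x_{12})Fu^{\otimes k}\big\rangle\,d\mu(u).$$
\end{lemma}

\begin{proof}
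We may assume that the range of $F$ is symmetric in $x_1,x_2$. Fix $0<\sigma<1$. For $K\le\sigma$ let $f=(1-2\Delta)^{-1}(V^K-V^\sigma)$. Then
$$\|f\|_2+\||x|\nabla f\|_2\lesssim\sigma^{1/2},\qquad\|f\|_\infty\lesssim\log(2/K).$$
The first bound follows from $|\hat f(p)|\lesssim\min(1,\sigma|p|)\jb p^{-2}$ and $\|\nabla\widehat{V^K}\|_4=CK^{1/2}$. The second follows from the logarithmic singularity of the Green function.

For $X=f(x_{12})[F]$ we compute
$$[H_0,X]=(V^K-V^\sigma)_{12}[F]-f[F]-2\nabla f\cdot(\nabla_1-\nabla_2)[F]+f\big[[H_0,F]\big].$$
By symmetry, the kernel of $(\nabla_1-\nabla_2)[F]$ vanishes at $x_{12}=0$. So Lemma~\ref{lem:scales} applies with $\eta\lesssim\sigma^{1/2}$ to the last three terms, and also to $X$ and $X^*$.

Insert $\sum_{K\le\sigma}X_K$ in \eqref{eq:stat}. The interactions among the first $k$ particles contribute $O(N^{-1}\log^2N)$. Those with the other particles contribute $O(\sigma^{1/2})$, by \eqref{eq:ext} and \eqref{eq:sum}. The finitely many $K>\sigma$ are negligible by \eqref{eq:notriple}. Since $K^2V^K(Kx)=V(x)$, we obtain
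$$\limsup_{N\to\infty}\Big|\sum\omega(V_{12}[F]_K)-\Gamma(V^\sigma_{12}F)\Big|\lesssim\sigma^{1/2},$$
where, to make $V^\sigma_{12}F$ a test operator, we take for $V^\sigma$ throughout this proof the dilate of a smooth even function of compact support with the same integral as $V$. The bounds on $f$ are unaffected by this choice.

Finally let $\sigma\to0$ in $\int(V^\sigma_{12}F)(u)\,d\mu$. The integrand converges pointwise and is $O(\|u\|_-^{2k-2})$, which is integrable.
\end{proof}

For a polynomial $\phi$ in $u,\bar u$ with Schwartz coefficients and for $u\in L^4$, let $\cL\phi(u)$ be the derivative of $\phi$ in the direction $i\Delta u-ib|u|^2u$.

\begin{lemma}[\textbf{Liouville equation}]\label{lem:liou}\mbox{}\\
We have $\int\|u\|_-^8\|u\|_{L^4}^4\,d\mu<\infty$, and $\int\cL F\,d\mu=0$ for all test operators with $k\ge5$.
\end{lemma}

\begin{proof}
Take $V\ge0$ as above with $\int V=1$, a four-body test operator $F_0\ge0$, and a two-body test operator $Q$. Then
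$$V^K\otimes F_0\ge\big(Q^*V^K+V^KQ-Q^*V^KQ\big)\otimes F_0 .$$
Apply $\sum K^2\omega([\,\cdot\,]_K)$. The left side gives $\omega(V_{12}\otimes\sum[F_0]_K)$, which is bounded by a Schwartz seminorm $C(F_0)$. On the right, use Lemma~\ref{lem:contact} for the first two terms. For the third, $Q^*V^KQ$ converges as a test operator when $K\to0$, and each fixed $K$ is negligible. With $q_u(x)=(Qu^{\otimes2})(x,x)$ we get
$$\int F_0(u)\Big(2\,\mathrm{Re}\,\langle u^2,q_u\rangle-\|q_u\|^2\Big)d\mu\le C(F_0).$$
We may choose $Q$ so that $q_u=\pi((\pi'u)^2)$, where $\pi,\pi'$ project on finitely many Hermite functions. Letting $\pi'\to1$ and then $\pi\to1$ gives $\int F_0(u)\|u\|_{L^4}^4\,d\mu\le C(F_0)$. Summing over Hermite projectors $F_0$ proves the first claim.

Now insert $\sum[F]_K$ in \eqref{eq:stat}. By Lemma~\ref{lem:scales} the interactions among the first $k$ particles are negligible, so
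\begin{equation}\label{eq:hier}
\Gamma_N([H_0,F])+\sum_{i\le k}\sum_K\omega\big(\big[w_{i,k+1},[F]_K\big]\big)\to0 .
\end{equation}
Consider $\sum\omega(w_{1,k+1}[F]_K)$. By \eqref{eq:ext} and \eqref{eq:tight}, replacing $F$ by $F'=(F\otimes1)\Xi^{k+1}$ changes it by $O(\Lambda^{-1/4})$. As $F'$ is a test operator on $k+1$ particles, Lemma~\ref{lem:contact} applies to it. In the resulting integral, the integrand is $O(\|u\|_{L^4}^2\|u\|_-^{2k-2})$ uniformly in $\Lambda$. Letting $\Lambda\to\infty$ we find
$$\sum\omega(w_{1,k+1}[F]_K)\to b\int\big\langle u^{\otimes k},|u(x_1)|^2Fu^{\otimes k}\big\rangle\,d\mu .$$
The other terms follow by relabeling and taking adjoints. So \eqref{eq:hier} becomes $\int\cL F\,d\mu=0$.
\end{proof}

\begin{lemma}[\textbf{Invariance}]\label{lem:inv}\mbox{}\\
If $f\ge0$ is continuous on $\B$ and $f(0)=0$, then $\int f\circ S_t\,d\mu=\int f\,d\mu$ for all $t>0$.
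\end{lemma}

\begin{proof}
Since $\mu$ may be infinite, we change the time variable. Let $\Theta=\theta^5$, and multiply $\mu$ by a constant so that $\Theta\mu$ is a probability measure. Let $l_j(u)$ be the real and imaginary parts of the Hermite coefficients of $u$. The map
$$\iota=(\Theta,\Theta l_1,\Theta l_2,\dots)$$
is a homeomorphism from $\B$ onto a compact subset of $\R^{\mathbb N}$. The functions $c_j=\cL\iota_j/\Theta$ are $\Theta\mu$-integrable by Lemma~\ref{lem:liou}.

If $\phi$ is a polynomial, the non-constant terms of $\phi\circ\iota$ have degree at least $5$ in both $u$ and $\bar u$. Hence $\int\cL(\phi\circ\iota)\,d\mu=0$: use Lemma~\ref{lem:liou} when the two degrees agree, and phase invariance otherwise. This extends to smooth cylindrical $\phi$ by approximation.

The superposition principle now provides a random continuous curve $v(s)\in\B$, $0\le s\le1$, with law $\Theta\mu$ at each $s$, such that
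$$\partial_sv=\Theta(v)^{-1}\big(i\Delta v-ib|v|^2v\big)$$
weakly wherever $v\ne0$. By Lemma~\ref{lem:liou}, $\int_0^1\|v\|_{L^4}^4\,ds<\infty$ almost surely. By uniqueness, $v$ follows the NLS flow away from $0$, with the time change $dt=ds/\Theta(v)$.

By monotone convergence we may assume that $f$ vanishes near $0$. By \eqref{eq:weakcont}, so does $\tilde f=\int_0^tf\circ S_\tau\,d\tau$. Thus $s\mapsto\tilde f(v(s))$ is Lipschitz, with bounded derivative $\Theta(v)^{-1}(f\circ S_t-f)(v)$. Its expectation does not depend on $s$, which is the claim.
\end{proof}

\subsection{Conclusion}

By Dodson's theorem, the clusters described by $\mu$ must disperse. The last ingredient is that a stationary state cannot emit dispersing clusters. Let $\varphi=\pi^{-1/2}e^{-|x|^2/2}$, $\varphi_t=e^{it\Delta}\varphi$ and $F_t=|\varphi_t\rangle\langle\varphi_t|^{\otimes5}$.

\begin{lemma}[\textbf{No outgoing flux}]\label{lem:flux}\mbox{}\\
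We have $\Gamma(F_t)\lesssim t^{-1/2}$ for $t>0$.
\end{lemma}

\begin{proof}
In any orthonormal Jacobi coordinates, $[F_t]_K$ is a constant times the projector on $\varphi_{t,K}^{\otimes4}$, where $\varphi_{t,K}=K\varphi_t(K\,\cdot)$. With $Z=K^{-2}(1+2it)$, the overlaps of these Gaussians are
$$O=|\langle\varphi_{t,K},\varphi_{t',K'}\rangle|=\frac{2\sqrt{\mathrm{Re}\,Z\;\mathrm{Re}\,Z'}}{|Z+\overline{Z'}|}.$$
Integrating in $t'$ gives $\int O^3dt'\lesssim\min(K/K',K'/K)$, hence
\begin{equation}\label{eq:overlap}
\sup_{t,K}\sum_{K'}\int O^3\,dt'<\infty .
\end{equation}
By Schur's test, $X=\sum_K\int_{t_0}^\infty[F_t]_K\,dt$ is bounded uniformly in $t_0\ge0$. Conjugating by $e^{isH_0}$ replaces $t_0$ by $t_0-K^2s$, so $i[H_0,X]=\sum K^2[F_{t_0}]_K$.

Let $i\le5$ and $j\ne i$. We can choose the Jacobi coordinates so that $w_{ij}$ depends on only one of the four relative ones. As $\|\varphi_{t,K}\|_\infty\lesssim K/\jb t$,
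$$\big|\big\langle\varphi_{t,K}^{\otimes4},|w_{ij}|\,\varphi_{t',K'}^{\otimes4}\big\rangle\big|\lesssim\frac{KK'}{\jb t\jb{t'}}\,O^3,$$
uniformly in the remaining variables. By \eqref{eq:overlap}, $\||w_{ij}|^{1/2}X\Psi\|^2\lesssim\int_{t_0}^\infty\jb t^{-2}\Gamma_N(F_t)\,dt$. So \eqref{eq:stat} gives, uniformly in $t_0\ge0$,
$$\Gamma_N(F_{t_0})\le o(1)+C\Big(\int_{t_0}^\infty\jb t^{-2}\,\Gamma_N(F_t)\,dt\Big)^{1/2}.$$
For each $N$, $\sup_{t\ge0}\Gamma_N(F_t)$ is finite. The inequality first shows that it is bounded uniformly in $N$, and then yields the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:quasi}]
For any $g=e^{i\xi\cdot x}e^{-ia\cdot p}$, the function $e^{it\Delta}g\varphi$ is, up to a phase, a translate and boost of $\varphi_t$. Its projector therefore has the same average $[F_t]$. By Lemmas~\ref{lem:mu} and~\ref{lem:inv},
$$\Gamma(F_t)=\int\big|\langle e^{it\Delta}g\varphi,u\rangle\big|^{10}d\mu=\int\big|\langle g\varphi,e^{-it\Delta}S_tu\rangle\big|^{10}d\mu .$$
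Let $t\to\infty$. Dodson's theorem, Fatou's lemma and Lemma~\ref{lem:flux} give $\langle g\varphi,u_+\rangle=0$ for $\mu$-almost every $u$. Countably many $g\varphi$ span a dense subspace of $L^2$, so $\|u\|=\|u_+\|=0$ almost everywhere. This means $\mu=0$, which contradicts Lemma~\ref{lem:mu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y=W_{12}+\cW_{12}$. Split $\Psi=\sum_j\Psi_j$ according to disjoint spectral intervals of $H$ of length $1/T$ in $(-\infty,\eps_0N]$. Choose a Schwartz function $\phi$ with $|\phi|\ge1$ on $[-1,1]$ and $\hat\phi$ compactly supported. The functions $t\mapsto\phi(t/T)Y^{1/2}e^{-itH}\Psi_j$ have Fourier supports with bounded overlap. By Plancherel's theorem and Proposition~\ref{pro:quasi},
\begin{equation}\label{eq:full}
\int_{-T}^T\|Y^{1/2}e^{-itH}\Psi\|^2dt\lesssim\sum_j\int|\phi(t/T)|^2\,\frac{\|\Psi_j\|^2}T\,dt\lesssim\|\Psi\|^2 .
\end{equation}
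In the original units this contains \eqref{eq:main}.
\end{proof}

\subsection{The NLS limit}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:dyn}]
We return to the original units and write $w_N=N^{2\beta}w(N^\beta\cdot)$, and likewise $W_N$. By \eqref{eq:hartree} and Markov's inequality, projecting $\Psi_N$ on $\{H_N\le\eps_0N^{1+2\beta}\}$ changes it by $o(1)$ in norm. We do so, and denote by $\omega_t$ the expectation at time $t$. The form $\cW$ is scale invariant, up to a shift of the dyadic grid, so \eqref{eq:full} gives
\begin{equation}\label{eq:apriori}
\int_{|t|\le N^\kappa}\omega_t\big((W_N)_{12}+\cW_{12}\big)\,dt\lesssim1 .
\end{equation}
For a test operator $F$ and $X=f(x_{12})F$ or its adjoint, Cauchy--Schwarz gives
\begin{equation}\label{eq:simple}
\|X\|+\||w_N|_{i,k+1}^{1/2}X\|\lesssim\|f\|_2,\qquad\||w_N|_{ij}^{1/2}X\|\lesssim\|f\|_\infty\qquad(i,j\le k).
\end{equation}
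Similarly, with $\Psi_t=e^{-itH_N}\Psi_N$ and using \eqref{eq:weights},
\begin{equation}\label{eq:simple2}
\big\||w_N|_{1,k+1}^{1/2}F(1-\Xi^{k+1})\Psi_t\big\|^2\lesssim\Lambda^{-1/2}\big(1+\omega_t(\cW_{12})\big).
\end{equation}
Also $|\partial_t\omega_t(F)|\lesssim1+\omega_t((W_N)_{12})^{1/2}$. By \eqref{eq:apriori} the functions $\omega_t(F)$ are equicontinuous. Along a subsequence they converge to $\int F\,d\mu_t$, for a continuous curve of phase-invariant probability measures on $\B$.

We now run the proofs of Lemmas~\ref{lem:contact} and~\ref{lem:liou} at a single scale. Replace $\Gamma_N(F)$ by $\int\phi(t)\omega_t(F)\,dt$ with $0\le\phi\in C_c^\infty(\R)$, and take $K=N^{-\beta}$ in $V^K$ and $f$. The bounds \eqref{eq:apriori}, \eqref{eq:simple} and \eqref{eq:simple2} replace \eqref{eq:norm}, Lemma~\ref{lem:scales} and \eqref{eq:tight} respectively. Instead of \eqref{eq:stat} we use
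$$\int\phi\;\omega_t(i[H_N,X])\,dt=-\int\phi'\,\omega_t(X)\,dt .$$
For the operator $X=f(x_{12})F$ of Lemma~\ref{lem:contact} the right side is $O(\sigma^{1/2})$, like the other errors there. The measures are finite, so no lower bound on $k$ is needed and the factor $F_0$ is omitted. The outcome is
$$\iint\|u\|_{L^4}^4\,d\mu_t\,dt\lesssim1,\qquad\frac d{dt}\int F\,d\mu_t=\int\cL F\,d\mu_t .$$
By the superposition principle in the coordinates $l_j$ and uniqueness for \eqref{eq:nls}, $\mu_t$ is transported by $S_t$. This proves the first claim, and \eqref{eq:unif} on compact time intervals.

For large times, let $v$ be a normalized Schwartz function close to the scattering state $(u_0)_+$, and let $v_t=e^{it\Delta}v$. Then
$$\Big|\frac d{dt}\langle v_t,\gamma^{(1)}_N(t)v_t\rangle\Big|\lesssim\|v_t\|_\infty\,\omega_t\big((W_N)_{12}\big)^{1/2}.$$
As $\|v_t\|_\infty\le C_v/t$, \eqref{eq:apriori} shows that $\langle v_t,\gamma_N^{(1)}(t)v_t\rangle$ varies by at most $C_vt_0^{-1/2}$ on $[t_0,N^\kappa]$. For $t_0$ large and then $N$ large, it is close to $1$ at $t_0$, hence on the whole interval. Since $v_t$ is close to $S_tu_0$ there, \eqref{eq:unif} follows. Negative times are treated in the same way.
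\end{proof}

\end{document}
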